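\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Xn}{\mathcal{L}_n}
\newcommand{\vre}{\varepsilon}
\newcommand{\df}{\stackrel{\mathrm{def}}{=}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\covrad}{covrad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\spa}{span}

\begin{document}
\title{Stability in the sup-norm and the diagonal group}
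\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shapira and Weiss proved that the closure of every orbit of the diagonal group in the space of lattices contains a stable lattice, and Solan proved that the orbit itself does. We show that every orbit contains lattices which are as close to being stable as we wish, and in which every subgroup of rank $k$ has a single Pl\"ucker coordinate of size at least $c^k$, with $c>0$ independent of the dimension $n$. Stability alone gives only $c=n^{-1/2}$. As a consequence the Mordell constant decays only exponentially: we replace the lower bound $n^{-n/2}$ by $54^{-n}$.
\end{abstract}
\maketitle

\section{Introduction}

Denote by $\Xn \df \SL_n(\R)/\SL_n(\Z)$ the space of lattices of covolume one in $\R^n$, and by $A$ the group of diagonal matrices with positive entries and determinant one. In this paper we strengthen a theorem of Shapira and Weiss about the orbits of $A$ in $\Xn$, and determine the order of decay of the Mordell constant.

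Let $\Lambda\subset\R^n$ be a discrete subgroup of rank $k=r(\Lambda)\ge1$, and let $M$ be an $n\times k$ matrix whose columns are a basis of $\Lambda$. The $k\times k$ minors $\det M_J$ are the Pl\"ucker coordinates of $\Lambda$. We consider their Euclidean norm and their sup-norm,
\[
|\Lambda| \df \Big(\sum_J (\det M_J)^2\Big)^{1/2}, \qquad
|\Lambda|_\infty \df \max_J |\det M_J|.
\]
The first of these is the covolume of $\Lambda$ in its span. For a lattice $x\subset\R^n$ put
\[
\alpha(x)\df\inf_{\{0\}\ne\Lambda\subset x}|\Lambda|^{1/r(\Lambda)},\qquad
\alpha_\infty(x)\df\inf_{\{0\}\ne\Lambda\subset x}|\Lambda|_\infty^{1/r(\Lambda)}.
\]
We have $\alpha\le1$ on $\Xn$, and $x\in\Xn$ is {\em stable} if $\alpha(x)=1$.

Building on work of McMullen \cite{McM}, Shapira and Weiss \cite[Theorem 1.1]{SW} showed that $\overline{Ax}$ contains a stable lattice for every $x\in\Xn$. Solan \cite{Solan} removed the closure:
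\begin{equation}\label{eq: Solan}
\text{for every } x\in\Xn, \text{ the orbit } Ax \text{ contains a stable lattice.}
\end{equation}
See \cite{ST} for related results in other groups. These theorems concern the Euclidean norm. For problems involving boxes the relevant quantity is $\alpha_\infty$, and since $\binom nk\le n^k$ one has
\[
n^{-1/2}\,\alpha(x)\le\alpha_\infty(x)\le\alpha(x).
\]
The factor $n^{-1/2}$ is really lost for some stable lattices, for instance for a rotation of $\Z^n$ containing $n^{-1/2}(1,\dots,1)$. Our main result says that the dependence on $n$ can be removed by moving along the orbit, at an arbitrarily small cost in $\alpha$.

\begin{theorem}\label{thm: main}
There is an absolute constant $c>0$ for which the following holds. For any $n$ and any $x\in\Xn$ the orbit $Ax$ contains a stable lattice $y$, and for any such $y$ and any $\vre\in(0,\frac12]$ there is $a\in A$, with all diagonal entries at least $1-\vre$, such that
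\begin{equation}\label{eq: main}
\alpha(ay)\ge 1-\vre \qquad\text{and}\qquad
\alpha_\infty(ay)\ge c\,\sqrt{\frac{\vre}{\log(1/\vre)}}.
\end{equation}
\end{theorem}

The existence of $y$ is Solan's theorem \eqref{eq: Solan}, which we use and do not reprove; the new assertion is \eqref{eq: main}. The dependence on $\vre$ in Theorem \ref{thm: main} is optimal up to the value of $c$, as we show in \S\ref{sec: example}. The examples given there concern the part of the orbit specified in the theorem. We do not know whether every orbit contains, somewhere else, a lattice for which $\alpha=1$ and $\alpha_\infty$ is bounded below by an absolute constant.

Besides \eqref{eq: Solan}, the proof of Theorem \ref{thm: main} uses results of Regev and Stephens-Davidowitz \cite{RS17,RS24} and the solution of the slicing problem by Klartag and Lehec \cite{KL}. If one asks only for a bound on $\alpha_\infty$, there is a second argument, which needs none of these results and gives explicit constants.

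\begin{theorem}\label{thm: explicit}
For any $n$ and any $x\in\Xn$ there is $y\in Ax$ such that $\alpha_\infty(y)\ge\frac1{153}$, and such that $\|v\|_\infty\ge\frac1{54}$ for all nonzero $v\in y$.
\end{theorem}

Our application is to Mordell's inverse problem for Minkowski's theorem on linear forms. A box $\mathcal B=\prod_i[-t_i,t_i]$ is {\em admissible} for $x$ if the origin is the only point of $x$ in its interior. The {\em Mordell constants} are
\[
\kappa(x)\df 2^{-n}\sup\{\Vol(\mathcal B):\mathcal B\text{ is admissible for }x\},
\qquad \kappa_n\df\inf_{x\in\Xn}\kappa(x);
\]
see \cite{GL} for their history. Shapira and Weiss deduced from their theorem that $\kappa_n\ge n^{-n/2}$, which confirmed a conjecture of Ramharter \cite{Ram}. In the preprint version of \cite{SW} they gained a bounded factor for certain $n$, and left open whether $n^{-n/2}$ is asymptotically optimal. We are not aware of a later improvement. It turns out that the true decay is exponential.

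\begin{corollary}\label{cor: Mordell}
For all $n\ge2$,
\[
54^{-n}\le\kappa_n\le\kappa_2^{\lfloor n/2\rfloor},
\qquad\text{where }\ \kappa_2=\tfrac{5+\sqrt5}{10}<1.
\]
The limit $\lim_{n\to\infty}\kappa_n^{1/n}$ exists and belongs to $[\frac1{54},1)$.
\end{corollary}

Only the lower bound is new here. The value of $\kappa_2$ is classical (see \cite{GL}), and the upper bound comes from direct sums.

\subsection{Acknowledgements}
Several ideas below are borrowed. Both of our arguments compare a minimizer $u$ of a sum of functions of one variable with the points $u\pm v$. This device goes back to Chebotarev's work on products of inhomogeneous linear forms (see \cite{GL}). The scheme of \S\ref{sec: random}, a random choice followed by passage to an extremal lattice vector, was suggested by the extraction of quasi-independent subsets from Sidon sets in the work of Pisier and Bourgain \cite{Pisier,Bourgain}. Lemma \ref{lem: John} is a known consequence of John's theorem (compare \cite{Nikolov}), Lemma \ref{lem: Gauss} is standard after Banaszczyk \cite{Ban}, and Lemma \ref{lem: transference} is an instance of a method of Yudin \cite{Yudin}. Proposition \ref{prop: theta} is a form of the reverse Minkowski theorem of \cite{RS24}. Closely related estimates, which also rest on \cite{RS17}, are proved by Letwin, Reis and Rothvoss \cite{LRR}. We claim no novelty for these four statements, and prove them for the reader's convenience.

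\section{Stable lattices and the sup-norm}\label{sec: stable}

From now on a {\em lattice} has full rank but arbitrary covolume, $x^*$ is the dual lattice of $x$, and $\|\cdot\|$ is the Euclidean norm. The functions $\alpha,\alpha_\infty$ are homogeneous of degree one. If $b$ is a diagonal matrix with diagonal entries at least $t>0$, then $b$ multiplies each $k\times k$ minor by at least $t^k$, and so
\begin{equation}\label{eq: monotone}
\alpha(bx)\ge t\,\alpha(x).
\end{equation}

Here is the plan of the proof of Theorem \ref{thm: main}. In \S\ref{sub: vectors} we find a condition on the individual vectors of a lattice which bounds $|\Lambda|_\infty$ from below for subgroups of all ranks. In \S\ref{sec: random} we show that any lattice $y$ can be made to satisfy this condition by stretching the coordinate axes, and that the cost in covolume is controlled by the Gaussian sum
\[
\Theta_y(t)\df\sum_{v\in y}e^{-t\|v\|^2}\qquad(t>0).
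\]
Stability is used only in \S\ref{sub: theta}, to bound this sum.

\subsection{Reduction to a condition on vectors}\label{sub: vectors}

\begin{definition}
A lattice $x\subset\R^n$ is {\em peaked} if there are $\omega_1,\dots,\omega_n>0$ such that
\begin{equation}\label{eq: peaked}
\sum_{i=1}^n\omega_iv_i^2\le\sum_{i=1}^n\omega_iv_i^4\qquad\text{for all }v\in x.
\end{equation}
\end{definition}

For example $\Z^n$ is peaked. A nonzero vector in a peaked lattice obviously has a coordinate of absolute value at least one. The point of the definition is that something similar holds in every rank, whatever the weights are.

\begin{proposition}\label{prop: peaked}
If $x$ is peaked then $\alpha_\infty(x)\ge\sqrt\pi/4$.
\end{proposition}

We need two lemmas.

\begin{lemma}\label{lem: John}
Let $\Lambda\subset\R^n$ be a discrete subgroup of rank $k\ge1$. There are a lattice $L\subset\R^k$ and vectors $r_1,\dots,r_n$ spanning $\R^k$, with $\|r_i\|\le1$, such that
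\[
\Lambda=\{(\ip{r_1}{p},\dots,\ip{r_n}{p}):p\in L\}
\qquad\text{and}\qquad |\Lambda|_\infty\ge e^{-k/2}|L|.
\]
\end{lemma}

\begin{proof}
Let $m_1,\dots,m_n\in\R^k$ be the rows of a basis matrix $M$ of $\Lambda$. Choose $T\in\GL_k(\R)$ taking the ellipsoid of least volume containing the points $\pm m_i$ to the unit ball. Put $r_i\df Tm_i$ and $L\df(T^{\mathsf T})^{-1}\Z^k$. Everything is clear except for the inequality.

By John's theorem \cite{John} there are $c_i\ge0$ with $\sum c_ir_ir_i^{\mathsf T}=I$ and $\sum c_i=k$. For $|J|=k$ we have $|\det(r_i)_{i\in J}|=|\det M_J|/|L|$. So the Cauchy--Binet formula gives
\[
1=\sum_{|J|=k}\Big(\prod_{i\in J}c_i\Big)\frac{(\det M_J)^2}{|L|^2}
\le\frac{k^k}{k!}\cdot\frac{|\Lambda|_\infty^2}{|L|^2}
\le e^k\,\frac{|\Lambda|_\infty^2}{|L|^2}. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem: Gauss}
Let $L\subset\R^k$ be a lattice, let $Q$ be a positive definite symmetric matrix, and let $Z(Q)\df\sum_{p\in L}e^{-\ip{Qp}{p}/2}$. Then
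\begin{equation}\label{eq: Z lower}
Z(Q)\ge\frac{(2\pi)^{k/2}}{|L|\sqrt{\det Q}}.
\end{equation}
If $p\in L$ is chosen with probability $e^{-\ip{Qp}{p}/2}/Z(Q)$, then for any $r\in\R^k$,
\begin{equation}\label{eq: moments}
\E\ip rp^2\le\ip{Q^{-1}r}{r}
\qquad\text{and}\qquad
\E\ip rp^4\le\beta\ip{Q^{-1}r}{r}^2,
\end{equation}
where $\beta\df32/e^2$.
\end{lemma}

\begin{proof}
By Poisson summation, the $L$-periodic function
\[
u\mapsto\sum_{p\in L}e^{-\ip{Q(p-u)}{p-u}/2}
\]
has positive Fourier coefficients, so it is largest at $u=0$. Its mean value is the right hand side of \eqref{eq: Z lower}, and this proves \eqref{eq: Z lower}. Evaluating it at $u=Q^{-1}r$ we get $\E e^{\ip rp}\le e^{\ip{Q^{-1}r}{r}/2}$ for all $r$. Comparing second order terms at $r=0$ gives the first inequality in \eqref{eq: moments}. For the second we may assume that $\ip{Q^{-1}r}{r}=1$. Since $s^4\le16e^{-4}(e^{2s}+e^{-2s})$ for all real $s$, we obtain $\E\ip rp^4\le16e^{-4}\cdot2e^2=\beta$.
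\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: peaked}]
Let $\Lambda\subset x$ have rank $k\ge1$, and let $L,r_i$ be as in Lemma \ref{lem: John}. The matrix $S\df\sum\omega_ir_ir_i^{\mathsf T}$ is positive definite, and \eqref{eq: peaked} says that $\ip{Sp}{p}\le\sum\omega_i\ip{r_i}{p}^4$ for all $p\in L$. We apply Lemma \ref{lem: Gauss} to $Q_\tau\df\beta I+\tau S$, for $\tau\ge0$. Using $\|r_i\|\le1$ in the last inequality, we find
\begin{align*}
-\frac{d}{d\tau}\log Z(Q_\tau)
&=\frac12\,\E\ip{Sp}{p}
\le\frac12\sum_i\omega_i\,\E\ip{r_i}{p}^4
\le\frac\beta2\sum_i\omega_i\ip{Q_\tau^{-1}r_i}{r_i}^2\\
&\le\frac\beta2\sum_i\omega_i\|Q_\tau^{-1}r_i\|^2
=\frac\beta2\tr(SQ_\tau^{-2}).
\end{align*}
Each of the $k$ eigenvalues $s>0$ of $S$ contributes $\int_0^\infty s(\beta+\tau s)^{-2}d\tau=1/\beta$ to the integral of the trace. Since $Z(Q_\tau)\to1$ as $\tau\to\infty$, integration yields $\log Z(\beta I)\le k/2$. By \eqref{eq: Z lower},
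\[
|L|\ge\Big(\frac{2\pi}{e\beta}\Big)^{k/2}=\Big(\frac{\pi e}{16}\Big)^{k/2},
\]
and hence $|\Lambda|_\infty\ge(\pi/16)^{k/2}$.
\end{proof}

\subsection{Gaussian sums over stable lattices}\label{sub: theta}

\begin{proposition}\label{prop: theta}
There is an absolute constant $C_0>0$ such that for any stable $y\in\Xn$ and any $t\ge C_0$,
\[
\log\Theta_y(t)\le2n\,e^{-t/C_0}.
\]
\end{proposition}

We write $\covrad(x)\df\max_u\min_{v\in x}\|u-v\|$, and rely on the following known results.

\begin{enumerate}
\item[(a)] There is an absolute constant $K$ such that $\covrad(y)^2\le Kn$ for all $n\ge1$ and all stable $y\in\Xn$. This was proved in \cite{RS24} assuming the slicing conjecture, which is now a theorem \cite{KL}. For another proof, with $K=2e/\pi$, see \cite[Theorem 1.2]{LRR}.

\item[(b)] For a lattice $z\subset\R^n$ and $s>0$, the function
\[
f(u)=\sum_{w\in z}e^{-s\|w+u\|^2}\Big/\sum_{w\in z}e^{-s\|w\|^2}
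\]
satisfies $f(2u)\ge f(u)^4$ for all $u\in\R^n$ \cite[Corollary 2.2]{RS17}.

\item[(c)] The dual of a stable lattice is stable. Any lattice $z$ has a filtration $\{0\}=\Lambda_0\subsetneq\dots\subsetneq\Lambda_m=z$ by primitive subgroups, such that the orthogonal projection $\Lambda_j'$ of $\Lambda_j$ to $(\spa\Lambda_{j-1})^\perp$ is $e^{\mu_j}$ times a stable lattice in its span, with $\mu_1<\dots<\mu_m$. See \cite{Grayson} or \cite[\S2]{RS24}.
\end{enumerate}

\begin{lemma}\label{lem: covrad}
If $y\in\Xn$ is stable and $T\in\GL_n(\R)$, then
\[
\covrad(Ty)^2\le K\tr(T^{\mathsf T}T).
\]
\end{lemma}

\begin{proof}
Apply (c) to $z=Ty$, and let $\nu_1\le\dots\le\nu_n$ be the list in which each $\mu_j$ appears $r(\Lambda_j')$ times. Approximating a given point successively in $\Lambda'_m,\dots,\Lambda'_1$, whose spans are mutually orthogonal, we get from (a) that
\[
\covrad(Ty)^2\le\sum_j\covrad(\Lambda_j')^2\le K\sum_ie^{2\nu_i}.
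\]
Let $e^{s_1}\le\dots\le e^{s_n}$ be the singular values of $T$. If $k=r(\Lambda_j)$ then, since $|T^{-1}\Lambda_j|\ge1$,
\[
\nu_1+\dots+\nu_k=\log|\Lambda_j|\ge s_1+\dots+s_k,
\]
with equality for $k=0$ and $k=n$. Between consecutive ranks $r(\Lambda_j)$ the sum on the left is an affine function of $k$, and the sum on the right is convex. So the inequality between the sums holds for all $k$. That is, $(s_i)$ majorizes $(\nu_i)$, and by convexity $\sum e^{2\nu_i}\le\sum e^{2s_i}=\tr(T^{\mathsf T}T)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: theta}]
Put $C_0\df2\pi^2K$ and $F\df\log\Theta_y$. Fix $t>0$, choose $v\in y$ with probability $e^{-t\|v\|^2}/\Theta_y(t)$, and let $T$ be the positive definite square root of $\E\,vv^{\mathsf T}$. By Poisson summation,
\[
f(u)\df\E\cos(2\pi\ip uv)
\]
is the function in (b), for $z=y^*$ and $s=\pi^2/t$. Near the origin we have $f(u)=1-2\pi^2\|Tu\|^2+O(\|u\|^4)$. Therefore, for every $u$,
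\[
f(u)\ge\lim_{j\to\infty}f(2^{-j}u)^{4^j}=e^{-2\pi^2\|Tu\|^2}.
\]
By Lemma \ref{lem: covrad}, each coset of $y^*$ contains a point $u$ with $\|Tu\|^2\le K\,\E\|v\|^2$. As $f$ is $y^*$-periodic, it is everywhere at least $\exp(-C_0\,\E\|v\|^2)$. On the other hand its mean value is the probability that $v=0$, namely $e^{-F(t)}$. Thus
\[
F(t)\le C_0\,\E\|v\|^2=-C_0F'(t).
\]
By \eqref{eq: moments} with $Q=2tI$ we have $\E\|v\|^2\le n/(2t)$, so $F(C_0)\le n/2$. The differential inequality now gives $F(t)\le\frac n2e^{1-t/C_0}$ for $t\ge C_0$.
\end{proof}

\subsection{Stretching the axes}

The main step is the following statement, which applies to arbitrary lattices.

\begin{theorem}\label{thm: stretch}
There are absolute constants $c_1,C_1>0$ such that for any lattice $y\subset\R^n$, any $t>0$ and any $\eta\in(0,1)$, there is a diagonal matrix $b$, with all diagonal entries at least $1$, satisfying
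\[
\log\det b\le\eta n+\frac{C_1}{\eta}\log\Theta_y(t)
\qquad\text{and}\qquad
\alpha_\infty(by)\ge c_1\sqrt{\eta/t}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm: main} assuming Theorem \ref{thm: stretch}]
The orbit contains a stable lattice by \eqref{eq: Solan}. Let $y$ be any stable lattice, and set
\[
\eta\df\frac{\vre}{1+2C_1},\qquad t\df2C_0\log\frac1\eta.
\]
Since $\eta\le\frac12$ we have $t\ge C_0$, and Proposition \ref{prop: theta} gives $\log\Theta_y(t)\le2\eta^2n$. So the matrix $b$ of Theorem \ref{thm: stretch} satisfies $\log\det b\le(1+2C_1)\eta n=\vre n$. The diagonal entries of $a\df(\det b)^{-1/n}b\in A$ are then at least $e^{-\vre}\ge1-\vre$, and $\alpha(ay)\ge1-\vre$ by \eqref{eq: monotone}. Finally
\[
\alpha_\infty(ay)\ge e^{-\vre}\alpha_\infty(by)\ge\frac{c_1}{2}\sqrt{\frac{\eta}{2C_0\log(1/\eta)}}.
\]
As $\vre\le\frac12$, the ratio $\log(1/\eta)/\log(1/\vre)$ is bounded by an absolute constant, and \eqref{eq: main} follows.
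\end{proof}

\section{A random minimization problem}\label{sec: random}

This section is devoted to Theorem \ref{thm: stretch}. We will minimize over $y$ a sum of functions of one variable, each of which grows quadratically and is strictly concave away from a discrete set of corners. If the coordinates of the minimizer stay away from the corners, concavity yields \eqref{eq: peaked}. We place the corners at random, so that the total amount of stretching needed to compensate for close encounters is small.

\subsection{Preparations in one variable}

For $w\in\R$ define
\[
q(w)\df\dist(w,2\Z)^2,\qquad
d(w)\df\min\{1,\,2\dist(w,2\Z+1)\},
\]
and
\[
H(w)\df e^{q(w)/2}\,d(w)^{-1/2}-1\in[0,\infty].
\]
The function $H$ has period $2$ and is integrable over a period. For $|w|\le\frac12$ we have $H(w)=e^{w^2/2}-1\le w^2$. So $\int_s^\infty H(w)w^{-2}dw$ is bounded for $s>0$, and is $O(1/s)$ as $s\to\infty$. Hence there is an absolute constant $C_2\ge1$ with
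\begin{equation}\label{eq: H}
z\int_{z/2}^\infty\frac{H(w)}{w^2}\,dw\le C_2\min\{z,1\}\qquad\text{for all }z>0.
\end{equation}
We fix
\[
\gamma\df\frac1{32C_2},\qquad \psi(w)\df w^2-(1+\gamma)q(w).
\]
Note that $\psi(0)=0$ and $\psi(w)\ge w^2-2$. The corners of $\psi$ are the odd integers.

\begin{lemma}\label{lem: second difference}
If $w\in\R$ and $0<h\le\sqrt\gamma\,d(w)^2/8$, then for all $s\in\R$,
\[
\psi(w+s)+\psi(w-s)-2\psi(w)\le2\gamma\Big(\frac{s^4}{h^2}-s^2\Big).
\]
\end{lemma}

\begin{proof}
Write $\Delta$ for the left hand side and $d=d(w)\in(0,1]$. If $|s|\le d/2$ then $w\pm s$ lie in one closed interval between consecutive odd integers. There $\psi$ is a quadratic polynomial with leading coefficient $-\gamma$, so $\Delta=-2\gamma s^2$.

Otherwise $\rho\df2|s|/d>1$ and $s^2\le\rho^2/4$. Since $0\le q\le1$ we have $\Delta\le2s^2+2(1+\gamma)$, and so
\[
\Delta+2\gamma s^2\le3s^2+3\le4\rho^4=\frac{64s^4}{d^4}\le\frac{2\gamma s^4}{h^2}.\qedhere
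\]
\end{proof}

Given $\eta\in(0,1)$, we define a random weight $\lambda$ and a random scale $\xi$. Let $U$ be uniformly distributed in $(0,1)$, and, independently of $U$, set
\begin{equation}\label{eq: law}
(\lambda,\xi)\df
\begin{cases}
(1,\,U)&\text{with probability }\eta,\\
(\eta,\,1+U)&\text{with probability }1-\eta.
\end{cases}
\end{equation}

\begin{lemma}\label{lem: expectation}
For every $z\in\R$,
\[
\E\Big[e^{-\lambda\psi(z/\xi)}\,d(z/\xi)^{-\gamma\lambda}\Big]\le e^{-\eta z^2/128}.
\]
\end{lemma}

\begin{proof}
Both sides are even in $z$ and equal to $1$ at $z=0$, so let $z>0$. Put $w\df z/\xi$, $m\df\min\{z,1\}$ and $\psi_0(w)\df w^2-q(w)$. Thus $\psi_0(w)\ge\max\{0,w^2-1\}$. Since $2\gamma\lambda\le1$, the random variable in question equals
\begin{equation}\label{eq: integrand}
e^{-\lambda\psi_0(w)}\big(1+H(w)\big)^{2\gamma\lambda}
\le e^{-\lambda\psi_0(w)}\big(1+2\gamma\lambda H(w)\big).
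\end{equation}
Conditioned on either case of \eqref{eq: law}, $w$ has density $z/w^2$ on a subinterval of $(z/2,\infty)$. By \eqref{eq: H} and the choice of $\gamma$,
\begin{equation}\label{eq: conditional}
\E\big[2\gamma\lambda H(w)\,\big|\,\lambda\big]\le\frac{\lambda m}{16}.
\end{equation}

Suppose first that $z\le4$. With probability at least $\eta m/2$ we have $\lambda=1$ and $\xi\le z/2$, and then $\lambda\psi_0(w)\ge3$. Therefore $\E e^{-\lambda\psi_0(w)}\le1-\eta m/4$. As $\E\lambda\le2\eta$, the expectation of \eqref{eq: integrand} is at most
\[
1-\frac{\eta m}4+\frac{\eta m}8\le e^{-\eta m/8}.
\]
This is enough, because $m\ge z^2/16$.

If $z>4$ then $\xi\le2$ gives $\psi_0(w)\ge z^2/4-1\ge z^2/8+1$. By \eqref{eq: conditional}, the conditional expectation of \eqref{eq: integrand} given $\lambda$ is at most
\[
e^{-\lambda(z^2/8+1)}(1+\lambda/16)\le e^{-\lambda z^2/8}\le e^{-\eta z^2/8}.\qedhere
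\]
\end{proof}

\subsection{The minimizer}

\begin{proof}[Proof of Theorem \ref{thm: stretch}]
Let $\delta\df\sqrt{\eta/(128t)}$, and let $(\lambda_i,\xi_i)$, $i=1,\dots,n$, be independent copies of \eqref{eq: law}. Define
\begin{gather*}
\Phi(v)\df\sum_{i=1}^n\lambda_i\,\psi\Big(\frac{v_i}{\delta\xi_i}\Big),\qquad
X\df\sum_{i=1}^n\log\max\{1,\xi_i^{-1}\},\\
Y\df\sum_{v\in y}e^{-\Phi(v)}\prod_{i=1}^nd\Big(\frac{v_i}{\delta\xi_i}\Big)^{-\gamma\lambda_i}\in[1,\infty].
\end{gather*}
We have $\E X=\eta n$. By independence and Lemma \ref{lem: expectation},
\[
\E Y\le\sum_{v\in y}e^{-\eta\|v\|^2/(128\delta^2)}=\Theta_y(t),
\]
and hence $\E\log Y\le\log\Theta_y(t)$. Put $C_1\df2/\gamma$. We can fix values of the $\lambda_i,\xi_i$ for which
\begin{equation}\label{eq: outcome}
X+\frac{C_1}{\eta}\log Y\le\eta n+\frac{C_1}{\eta}\log\Theta_y(t).
\end{equation}

Since $\Phi(v)\to\infty$ as $\|v\|\to\infty$, the minimum of $\Phi$ on $y$ is attained at some $u\in y$, and $\Phi(u)\le\Phi(0)=0$. Write $d_i\df d(u_i/(\delta\xi_i))$. Keeping only the term $v=u$ in $Y$, and using $d_i\le1$ and $\lambda_i\ge\eta$, we get $Y\ge\prod_id_i^{-\gamma\eta}$. In particular all the $d_i$ are positive. Let $b$ be the diagonal matrix with entries
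\[
b_i\df\max\{1,\xi_i^{-1}\}\,d_i^{-2}\ge1.
\]
Then $\log\det b\le X+\frac{2}{\gamma\eta}\log Y$, and \eqref{eq: outcome} gives the required bound on $\det b$.

It remains to bound $\alpha_\infty(by)$. The numbers $h_i\df\sqrt\gamma/(8\xi_ib_i)$ satisfy $0<h_i\le\sqrt\gamma\,d_i^2/8$. For $v\in y$ put
\[
v_i'\df\frac{v_i}{\delta\xi_ih_i}=\frac{8}{\delta\sqrt\gamma}\,b_iv_i.
\]
By the minimality of $u$ and Lemma \ref{lem: second difference},
\[
0\le\Phi(u+v)+\Phi(u-v)-2\Phi(u)\le2\gamma\sum_{i=1}^n\lambda_ih_i^2\big((v_i')^4-(v_i')^2\big).
\]
So the lattice $\frac{8}{\delta\sqrt\gamma}\,by$ is peaked, with weights $\omega_i=\lambda_ih_i^2$. Proposition \ref{prop: peaked} now shows that
\[
\alpha_\infty(by)\ge\frac{\sqrt\pi}{4}\cdot\frac{\delta\sqrt\gamma}{8}=c_1\sqrt{\eta/t},
\qquad\text{where }\ c_1\df\frac1{32}\sqrt{\frac{\pi\gamma}{128}}.\qedhere
\]
\end{proof}

This completes the proof of Theorem \ref{thm: main}.

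\section{Explicit bounds and Mordell's constant}\label{sec: Mordell}

Theorem \ref{thm: main}, with $\vre=\frac12$ and subgroups of rank one, already gives an exponential lower bound for $\kappa_n$. We now prove Theorem \ref{thm: explicit}. From the previous sections we use only Proposition \ref{prop: peaked}.

For $u\in\R^n$ write $N(u)\df\prod_i|u_i|$ and $P(u)\df\sum_i|u_i|^{1/2}$. The Voronoi cell of $x\in\Xn$ with respect to $P$ is the closed set
\[
V(x)\df\{u\in\R^n:P(u)\le P(u+v)\text{ for all }v\in x\}.
\]
It meets every coset of $x$, and so $\Vol(V(x))\ge1$. Consequently the $A$-invariant quantity
\[
\sigma(x)\df\sup\{N(u)^{1/n}:u\in V(ax),\ a\in A\}
\]
is positive. We first show that it suffices to bound $\sigma$ from below, and then obtain such a bound by comparing $\sigma(x)$ with $\sigma(x^*)$.

\begin{lemma}\label{lem: Voronoi}
Let $x\in\Xn$ and $0<s<\sigma(x)$. Then there is $y\in Ax$ such that $\alpha_\infty(y)\ge\frac{\sqrt\pi}{4}s$ and $\|v\|_\infty\ge\frac54s$ for all nonzero $v\in y$.
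\end{lemma}

\begin{proof}
Replacing $x$ by another point of its orbit, we may assume that there is $u\in V(x)$ with $N(u)^{1/n}>s$. Let $z\df\diag(|u_1|^{-1},\dots,|u_n|^{-1})\,x$, and let
\[
g(w)\df|1+w|^{1/2}+|1-w|^{1/2}-2.
\]
The inequalities $P(u+v)+P(u-v)-2P(u)\ge0$, for $v\in x$, mean that
\begin{equation}\label{eq: g}
\sum_i|u_i|^{1/2}g(v_i)\ge0\qquad\text{for all }v\in z.
\end{equation}

The function $g$ is even. For $|w|\le1$ the binomial series gives $g(w)\le-w^2/4$. On $[1,\infty)$ it is concave, with $g(\frac54)=0$ and $g'(\frac54)=\frac43$. So for $w=1+\tau$ with $\tau\ge0$,
\[
g(w)\le\frac{4\tau-1}{3}\le\frac{2\tau+5\tau^2}{4}\le\frac{w^4-w^2}{4};
\]
the middle inequality holds because $15\tau^2-10\tau+4$ has no real roots. We conclude that $g(w)\le(w^4-w^2)/4$ for all $w$, and that $g(w)<0$ for $0<|w|<\frac54$.

By \eqref{eq: g}, it follows that $z$ is peaked and has no nonzero vector in $(-\frac54,\frac54)^n$. In view of Proposition \ref{prop: peaked}, the lattice $y\df N(u)^{1/n}z\in Ax$ is as required.
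\end{proof}

By Minkowski's convex body theorem, the lemma implies in particular that $\sigma(x)$ is finite.

\begin{lemma}\label{lem: transference}
Let $x\in\Xn$ and $\delta>0$. If $\|w\|_\infty\ge\delta$ for all nonzero $w\in x^*$, then $\covrad(x)\le\sqrt n/(2\delta)$.
\end{lemma}

\begin{proof}
The cube $\mathcal C\df(-\frac\delta2,\frac\delta2)^n$ injects into the torus $\R^n/x^*$, which has volume one. For $h\in L^2(\mathcal C)$ let $\hat h(u)\df\int_{\mathcal C}h(\theta)e^{-2\pi i\ip u\theta}d\theta$. Parseval's identity on the torus gives
\begin{equation}\label{eq: Parseval}
\sum_{v\in x}|\hat h(u+v)|^2=\int_{\mathcal C}|h|^2\qquad\text{for every }u\in\R^n.
\end{equation}
Take $h(\theta)\df\prod_j\cos(\pi\theta_j/\delta)$. It vanishes on $\partial\mathcal C$, so $\widehat{\partial_jh}(u)=2\pi iu_j\hat h(u)$. Applying \eqref{eq: Parseval} to each $\partial_jh$ and summing, we obtain
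\[
4\pi^2\sum_{v\in x}\|u+v\|^2|\hat h(u+v)|^2=\int_{\mathcal C}\|\nabla h\|^2=\frac{n\pi^2}{\delta^2}\int_{\mathcal C}h^2.
\]
Together with \eqref{eq: Parseval}, this says that a weighted average of the numbers $\|u+v\|^2$, $v\in x$, equals $n/(4\delta^2)$. The least of them is thus at most $n/(4\delta^2)$.
\end{proof}

\begin{proposition}\label{prop: duality}
For any $x\in\Xn$ we have $\sigma(x^*)\le D\,\sigma(x)^7$, where
\[
D\df\tfrac{32}{5}\,e^2\,\big(4\,\Gamma(\tfrac14)\big)^8<9.3\cdot10^{10}.
\]
\end{proposition}

\begin{proof}
Let $0<s<\sigma(x^*)$, and write $\sigma\df\sigma(x)$ and $R\df2/(5s)$. The duals of the lattices in $Ax^*$ are the lattices in $Ax$. So by Lemmas \ref{lem: Voronoi} and \ref{lem: transference} there is $y\in Ax$ with $\covrad(y)\le R\sqrt n$.

Given $u\in V(y)$, choose $v\in y$ with $\|u+v\|\le R\sqrt n$. By H\"older's inequality, $P(u)\le P(u+v)\le n\sqrt R$. Also $N(u)\le\sigma^n$, by the definition of $\sigma$. Hence, off the coordinate hyperplanes, the indicator function of $V(y)$ is bounded above by
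\[
\prod_{i=1}^n\Big(\frac{\sigma}{|u_i|}\Big)^{7/8}\exp\Big(\frac{1-\sqrt{|u_i|/R}}{4}\Big).
\]
We integrate, take $n$-th roots, and substitute $\tau=16Rw^2$:
\[
1\le2\sigma^{7/8}e^{1/4}\int_0^\infty\tau^{-7/8}e^{-\frac14\sqrt{\tau/R}}\,d\tau
=4\sigma^{7/8}e^{1/4}(16R)^{1/8}\,\Gamma(\tfrac14).
\]
The eighth power of this inequality is $s\le D\sigma^7$. Now let $s\to\sigma(x^*)$. The numerical bound follows from $\Gamma(\frac14)<3.626$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: explicit}]
Applying Proposition \ref{prop: duality} to $x^*$ and to $x$ gives
\[
\sigma(x)\le D\,\sigma(x^*)^7\le D^8\sigma(x)^{49}.
\]
Since $0<\sigma(x)<\infty$, we get $\sigma(x)\ge D^{-1/6}$. As $(135/2)^6>9.4\cdot10^{10}$, Lemma \ref{lem: Voronoi} applies with $s=2/135$. For this value $\frac54s=\frac1{54}$ and $\frac{\sqrt\pi}{4}s>\frac1{153}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: Mordell}]
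Let $y=ax$ be as in Theorem \ref{thm: explicit}. The box $a^{-1}[-\frac1{54},\frac1{54}]^n$ is admissible for $x$, so $\kappa(x)\ge54^{-n}$.

A product $\mathcal B\times\mathcal B'$ is admissible for $x\oplus x'$ exactly when $\mathcal B$ is admissible for $x$ and $\mathcal B'$ is admissible for $x'$. Thus $\kappa(x\oplus x')=\kappa(x)\kappa(x')$, and $\kappa_{m+n}\le\kappa_m\kappa_n$. Since $\kappa_1=1$, this gives the upper bound. The limit exists by Fekete's lemma.
\end{proof}

\section{Optimality of the dependence on $\vre$}\label{sec: example}

We finish by showing that the function of $\vre$ in Theorem \ref{thm: main} has the correct order of magnitude, even if only subgroups of rank one are considered.

\begin{proposition}\label{prop: example}
For every $\vre\in(0,\frac14)$ there are arbitrarily large $n$ and stable lattices $y\in\Xn$ with the following property. If all diagonal entries of $a\in A$ are at least $1-\vre$, then there is a nonzero $v\in y$ with
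\[
\alpha_\infty(ay)\le\|av\|_\infty\le11\sqrt{\frac{\vre}{\log(1/\vre)}}.
\]
\end{proposition}

\begin{proof}
Let $j$ be the largest positive integer with $2^{j+1}\vre<j$. It exists, because the inequality holds for $j=1$ and fails for large $j$. Put $m\df2^j$. By maximality $4\vre m\ge j+1\ge2$. Hence $2^{j+1}\ge1/\vre$, and
\begin{equation}\label{eq: m}
4\vre m\ge j+1\ge\log(1/\vre).
\end{equation}
Let $W$ be a Hadamard matrix of order $m$, that is, a matrix with entries $\pm1$ and orthogonal columns. For any multiple $n$ of $m$, let $y$ be the direct sum of $n/m$ copies of $m^{-1/2}W\Z^m$. It is isometric to $\Z^n$, and so it is stable.

The diagonal entries $a_i$ of $a$ satisfy $\log a_i\ge-2\vre$ and $\sum\log a_i=0$. So at most $2\vre n$ of them exceed $e$, and one of the $n/m$ blocks contains at most $2\vre m<j$ such indices. By the pigeonhole principle, two of the $2^j$ columns of $W$ agree at all of these indices. Their difference, divided by $\sqrt m$, gives a nonzero $v\in y$ supported in this block, with $\|v\|_\infty=2/\sqrt m$ and with $v_i=0$ whenever $a_i>e$. By \eqref{eq: m},
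\[
\|av\|_\infty\le\frac{2e}{\sqrt m}\le4e\sqrt{\frac{\vre}{\log(1/\vre)}}.\qedhere
\]
\end{proof}

\end{document}
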